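# Edge states without the no-fold condition: the sharp resolvent expansion and resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a honeycomb Schrödinger operator with Dirac points at energy $E_D$, perturbed by a symmetry-breaking term of size $\delta$ that is modulated on the scale $1/\delta$. For rational edges, and under a spectral no-fold condition, Drouot and Weinstein expanded its resolvent near $E_D$ with a remainder $O(\delta^{-2/3})$. We show that the remainder is $O(1)$, which is optimal, and we extend this bound to irrational and curved edges.

We then remove the no-fold condition. For a rational edge and a generic bulk potential, the resolvent continues meromorphically across the real axis and obeys the same expansion. Its poles have width $O(\delta^\infty)$, and exponentially small width if the domain wall is analytic. Generically none of them is an eigenvalue, as conjectured by Fefferman, Lee-Thorp and Weinstein. We also prove the conjecture of Drouot and Weinstein that armchair edge states split by $O(\delta^\infty)$, and we show that the splitting is generically nonzero.

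## 1. Introduction

Two insulators obtained by opening the Dirac cones of a honeycomb medium in opposite ways can conduct along their interface. If the interface is a wide domain wall, the conducting modes, or *edge states*, are slow modulations of the Bloch waves at the Dirac points. Their envelopes solve an effective Dirac equation. A resolvent expansion makes this description complete, since it accounts for every state with energy near $E_D$.

Such edge states were constructed by Fefferman, Lee-Thorp and Weinstein [FLW]. Three resolvent expansions followed, each with a leading term of size $\delta^{-1}$. Drouot [D] treated zigzag-type edges, with remainder $O(\delta^{-1/3})$. Drouot and Weinstein [DW, Theorem 5.1] treated all rational edges, with remainder $O(\delta^{-2/3})$. Amenoagbadji and Weinstein [AW] treated straight irrational edges through a three-dimensional augmented operator, with remainder $O(\delta^{-3/4})$ in this normalization.

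These works assume a *no-fold condition*: the relevant bands reach the energy $E_D$ only at Dirac points. The condition fails on open sets of potentials. It is conjectured in [FLW, §1.4] that edge states then give way, generically, to long-lived metastable states; see also [DW, §3.2]. The closest result is due to Qiu and Zhang [QZ]. In a waveguide without a band gap, they construct a mode bifurcating from a Dirac point, which is resonant or embedded according to whether it couples to outgoing waves.

### 1.1. Summary of main results

- The remainder is $O(1)$, with explicit dependence on the distance to the effective spectrum. This holds for every Lipschitz modulation of the plane, hence uniformly for irrational and curved edges. For rational edges the order is optimal (Theorem 5.1, Corollary 5.2).
- At non-real energies, the part of the resolvent near the Dirac points obeys the expansion with no assumption on the rest of the band structure (Theorem 5.1).
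- For rational edges, the expansion extends across the real axis under a transversality condition, which we prove is generic. The poles have width $O(\delta^\infty)$, or $O(e^{-c/\delta})$ for analytic walls (Theorem 5.3).
- Armchair eigenvalues split by $O(\delta^\infty)$, as conjectured in [DW, §5.2.2], and by $O(e^{-c/\delta})$ for analytic walls (Theorem 5.4). Exponentially small valley coupling was predicted by a semiclassical analysis in [SMP].
- For generic media and *all* small $\delta$, failure of the no-fold condition leaves no edge state, and armchair edges open a gap (Theorem 5.5).

We do not treat real energies for the non-generic potentials that violate transversality. We do not prove lower bounds matching the exponential estimates.

### 1.2. Methods and organization

Sections 2–4 set up the model and its effective operators, and §5 states the theorems. The expansion is proved in §6, resonances are studied in §7, and genericity in §8.

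Sharp operator estimates from Bloch fibers go back to Birman and Suslina [BS]. We use Grushin problems [SZ] on spaces with detached asymptotics [NP]. The exponential bounds adapt a device from the theory of separatrix splitting [GL]: a bounded holomorphic function with a short period is nearly constant. The codimension count in §8.1 is in the spirit of [T, AHM].

### 1.3. Notation and conventions

- $\Lambda$ is the equilateral lattice with cell of area one, and $\Lambda^*$ is its dual, so that $\Lambda^*\cdot\Lambda\subset2\pi\mathbb Z$. The vertices of the Brillouin zone are $K$ and $K'=-K$ modulo $\Lambda^*$.
- $L^2_k$ is the space of locally square integrable $u$ with $u(x+v)=e^{ik\cdot v}u(x)$ for $v\in\Lambda$.
- $\mathcal P$, $\mathcal C$ and $\mathcal R$ denote parity, complex conjugation and rotation by $2\pi/3$. The $\sigma_j$ are the Pauli matrices, and $P=-2i\nabla$.
- Inner products are antilinear in the first slot. Constants do not depend on $\delta$.

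## 2. Preliminaries

We treat two geometries together.

*The plane* ($d=2$). Put $\mathscr H=L^2(\mathbb R^2)$, $y=x$ and $\mathcal B=\mathbb R^2/\Lambda^*$.

*The cylinder* ($d=1$). Let $\mathfrak v_1,\mathfrak v_2$ be a basis of $\Lambda$, and let $\mathfrak K_i\cdot\mathfrak v_j=\delta_{ij}$. The edge is $\mathbb R\mathfrak v_1$. Let $\mathscr L^2_{k_\parallel}$ consist of the functions with $u(x+\mathfrak v_1)=e^{ik_\parallel}u(x)$ that are square integrable on $\mathbb R^2/\mathbb Z\mathfrak v_1$. Fix $K_0\in\{K,K'\}$ and put
$$\mathscr H=\mathscr L^2_{K_0\cdot\mathfrak v_1},\qquad y=\mathfrak K_2\cdot x,\qquad \mathcal B=(K_0+\mathbb R\mathfrak K_2)\bmod\Lambda^*.$$
We identify $\xi\in\mathbb R$ with $\xi\mathfrak K_2\in\mathbb R^2$. The edge is of *armchair type* if the closed curve $\mathcal B$ contains both $K$ and $K'$, and of *zigzag type* otherwise.

In both geometries the Floquet–Bloch decomposition reads
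$$u=(2\pi)^{-d}\int_{\mathcal B}\tilde u(k)\,dk,\qquad \|u\|^2=(2\pi)^{-d}\int_{\mathcal B}\|\tilde u(k)\|^2_{L^2_k}\,dk .$$
The slow variable is $X=\delta y\in\mathbb R^d$, and $D=-i\nabla_X$.

## 3. Honeycomb medium with line defect

### 3.1. Dirac points and edge operators

Let $H^0=-\Delta+V$, where $V$ is a *honeycomb potential*: smooth, real, periodic, even and $\mathcal R$-invariant. Put $L=H^0-E_D$. We always assume the following, which holds for generic $V$ [FW].

**(H1)** The kernel of $L$ on $L^2_K$ has an orthonormal basis $\Phi^K_1$, $\Phi^K_2=\mathcal{PC}\Phi_1^K$. Moreover $\mathcal R\Phi_1^K=e^{2\pi i/3}\Phi_1^K$ and $\langle\Phi_1^K,P\Phi_2^K\rangle=v_F(1,i)$ with $v_F>0$.

Rotation invariance gives $\langle\Phi_j^K,P\Phi_j^K\rangle=0$. We set $\Phi_j^{K'}=\mathcal P\Phi_j^K$.

Let $W$ and $a$ be smooth, real and periodic, with $W$ odd and $a$ even. Define
$$Q[f]=fW+\operatorname{div}(fa\,\sigma_2\nabla),\qquad Q=Q[1].$$
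Since $\sigma_2$ is antisymmetric, $Q[f]=fQ+a\nabla f\cdot\sigma_2\nabla$ is of first order. For real $m\in W^{1,\infty}(\mathbb R^d)$, the edge operator is
$$H^\delta=H^0+\delta\,Q[m(\delta y)].$$
The cases $a=0$ and $W=0$ are the two models of [DW].

On the cylinder we study $H^\delta$ on $\mathscr L^2_{K_0\cdot\mathfrak v_1+\delta\mu}$. We transport it to $\mathscr H$ by conjugating with $e^{i\delta\mu\ell\cdot x}$, where $\ell\cdot\mathfrak v_1=1$ and $\ell\perp\mathfrak K_2$. In the plane we set $\mu=0$. In both cases we obtain the self-adjoint operator
$$A=\frac{H^\delta-E_D}{\delta}=\delta^{-1}L+m(\delta y)Q+\mu\,\ell\cdot P+O_{H^1\to L^2}(\delta). \tag{3.1}$$

A *domain wall* is an element of the separable affine Fréchet space
$$\mathcal W=\{\kappa\in C^\infty(\mathbb R,\mathbb R):\ e^{\sigma|X|}\partial^n(\kappa-\operatorname{sgn}X)\to0\text{ as }|X|\to\infty,\text{ for all }n\ge0\},$$
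where $\sigma>0$ is fixed. We call $\kappa$ *$\rho$-analytic* if it extends holomorphically to a neighborhood of $|\operatorname{Im}X|\le\rho$, with $|\kappa-\operatorname{sgn}\operatorname{Re}X|+|\kappa'|\le Ce^{-\sigma|\operatorname{Re}X|}$ on this strip. If $\sigma<2$, then $\tanh$ is $\rho$-analytic for every $\rho<\pi/2$.

### 3.2. The no-fold and transversality conditions

Let $\mathcal F$ be the set of $k\in\mathcal B$ such that $L$ has a kernel on $L^2_k$. Let $\Phi^k$ be a column vector listing an orthonormal basis of that kernel. The no-fold condition is:

**(H2)** $\mathcal F\subset\{K,K'\}$.

On the cylinder we replace it by a weaker condition.

**(H2′)** At every $k\in\mathcal F\setminus\{K,K'\}$, the kernel is one-dimensional and $\langle\Phi^k,\mathfrak K_2\cdot P\Phi^k\rangle\ne0$.

Under (H2′) these points are isolated. We call them *Fermi points* and denote them $k_1,\dots,k_p$. Along $\mathcal B$, the number of eigenvalues below $E_D$ changes by $\pm1$ at each $k_j$, and it is the same on both sides of a Dirac point. Hence **$p$ is even**. Condition (H2) is the case $p=0$.

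For example, consider the standard armchair edge, and a weak potential with $E_D$ close to $|K|^2$. The curve $\mathcal B$ contains $0$, where one eigenvalue lies below $E_D$. It also contains the midpoint of a side of the Brillouin zone, where two do. So (H2) fails for all such potentials.

## 4. Effective Dirac operators

For a periodic operator $T$ and $k\in\mathcal F$, let $\langle T\rangle_k$ be the matrix $\langle\Phi^k_i,T\Phi^k_j\rangle$. Put $h_k(\xi)=\langle\xi\cdot P\rangle_k$. We call $k$ *elliptic* if $h_k(\xi)$ is invertible for all nonzero $\xi\in\mathbb R^d$. Dirac points are elliptic, because
$$h_{\pm K}(\xi)=\pm v_F(\xi_1\sigma_1-\xi_2\sigma_2).$$
Fermi points on the cylinder are elliptic by (H2′).

The antiunitary map $\mathcal{PC}$ preserves each $L^2_k$, commutes with $L$, and anticommutes with $Q$. Therefore
$$\langle Q\rangle_{K_\star}=\vartheta^{K_\star}\sigma_3\quad(K_\star=K,K'),\qquad \langle Q\rangle_k=0\ \text{ if the kernel at $k$ is one-dimensional}. \tag{4.1}$$

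Let $\mathcal K$ be a finite set of elliptic points. Unless stated otherwise, $\mathcal K=\mathcal F$. Stack the $\Phi^k$, $k\in\mathcal K$, into one column $\Phi$, and let $h$ and $\langle T\rangle$ be the corresponding block-diagonal matrices. Define
$$J\alpha(x)=\delta^{d/2}\,\Phi(x)^\top\alpha(\delta y),\qquad \mathcal D=h(D)+m(X)\langle Q\rangle+\mu\,h(\ell).$$
The operator $J$ is bounded uniformly in $\delta$. Under (H2) on the cylinder, $J^*$ and $\mathcal D$ are the averaging operator and the Dirac operator of [DW], up to a choice of basis.

Fix a cutoff $\chi\in C_c^\infty(\mathbb R^d;[0,1])$ with small support and equal to $1$ near $0$. Let $\Pi_{\rm near}$ multiply $\tilde u(k+\xi)$ by $\chi(\xi)^2$ near each $k\in\mathcal K$, and by $0$ elsewhere.

For the rest of this section we work on the cylinder, with $m=\kappa\in\mathcal W$, and assume (H2′) and

**(H3)** $\vartheta^{K_\star}\neq0$ for the Dirac points $K_\star\in\mathcal B$.

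Let $\theta(\mu)^2$ be the minimum of $(\vartheta^{K_\star})^2+v_F^2|\ell|^2\mu^2$ over these points. In $(-\theta(\mu),\theta(\mu))$, each Dirac block of $\mathcal D$ has discrete simple spectrum, with exponentially decaying eigenfunctions. For $\mu=0$, zero is an eigenvalue of each block. See [DW, §4.2].

By (4.1), the block at a Fermi point $k_j$ is $v_jD+\mu v_j'$, with real constants $v_j\neq0$ and $v_j'$. Put $s_j=\operatorname{sgn}v_j$ and $\eta_j^0=(z-\mu v_j')/v_j$. For $\operatorname{Im}z>0$, the resolvent of this block is
$$f\longmapsto\frac{i}{v_j}\int_{-s_j\infty}^Xe^{i\eta_j^0(X-X')}f(X')\,dX'. \tag{4.2}$$
On exponentially decaying $f$, this formula continues across the real axis. We write $\mathscr H_\gamma$ and $H^s_\gamma$ for the spaces with weight $\cosh(\gamma X)^{\operatorname{sgn}\gamma}$.

The last hypothesis, used only in Theorem 5.5, excludes exact selection rules.

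**(H4)** For all nonzero $\phi,\psi$ in the span of the components of $\Phi$, there is $f\in C_c^\infty(\mathbb R)$ with $\langle\phi,Q[f(y)]\psi\rangle\neq0$. The inner product is taken over the cylinder.

## 5. Main results: resolvent expansion and edge states

### 5.1. Resolvent expansion

Write $R^\delta(z)=(H^\delta-E_D-\delta z)^{-1}=\delta^{-1}(A-z)^{-1}$.

**Theorem 5.1.** *Assume (H1) and fix $M>0$. In either geometry there are $C,\delta_0>0$ such that the following hold for $0<\delta<\delta_0$ and $\|m\|_{W^{1,\infty}}+|\mu|+|z|\le M$.*

*(a) Assume (H2), or (H2′) on the cylinder. Let $\epsilon(z)=\min\{1,\operatorname{dist}(z,\sigma(\mathcal D))\}$. If $\epsilon(z)\ge C\delta$, then $R^\delta(z)$ exists and*
$$\Big\|R^\delta(z)-\frac1\delta J(\mathcal D-z)^{-1}J^*\Big\|\le\frac{C}{\epsilon(z)^2}. \tag{5.1}$$
*On the cylinder, the left side is at least $1/C$.*

*(b) Make no assumption on $\mathcal F$, and let $\mathcal K=\mathcal B\cap\{K,K'\}$. For non-real $z$,*
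$$\Big\|\Pi_{\rm near}R^\delta(z)-\frac1\delta J(\mathcal D-z)^{-1}J^*\Big\|\le\frac C{|\operatorname{Im}z|^{2}}. \tag{5.2}$$
*Suppose also that the kernel is one-dimensional at the other points of $\mathcal F$. Let $R^\delta_0(z)$ be the resolvent for $m=0$. Then*
$$\big\|(1-\Pi_{\rm near})\big(R^\delta(z)-R_0^\delta(z)\big)\big\|\le C|\operatorname{Im}z|^{-2}. \tag{5.3}$$

Thus the metallic modes do not feel the defect at leading order. The planar statement includes $m(X)=\kappa(\mathbf n\cdot X)$ for every unit vector $\mathbf n$, with no arithmetic condition.

It also applies to the augmented operator. Let $A_{\rm aug}$ act on $L^2(\mathbb R_t;L^2_k)$, and be obtained from the planar $A$ by replacing $\nabla$ with $\nabla_x+\mathbf n\partial_t$ and $m(\delta x)$ with $\kappa(\delta t)$. Up to a change of variables, this is the operator of [AW]. Put
$$\mathcal D_{\rm aug}=\delta^{-1}h(-i\nabla_x-i\mathbf n\partial_t)+\kappa(\delta t)\langle Q\rangle,$$
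with the $K_\star$ block acting on $L^2(\mathbb R;L^2_{k-K_\star})^2$. Fourier series in $x$ split it into countably many one-dimensional Dirac operators.

**Corollary 5.2.** *Under (H1) and the planar (H2), for bounded non-real $z$,*
$$\big\|(A_{\rm aug}-z)^{-1}-\Phi^\top(\mathcal D_{\rm aug}-z)^{-1}\overline\Phi\big\|\le C\delta\,|\operatorname{Im}z|^{-2}.$$

The corresponding error in [AW], where only a subfamily of the blocks is retained, is $O(\delta^{1/4})$.

### 5.2. Resonances and armchair splitting

From now on we work on the cylinder, with $m=\kappa\in\mathcal W$. Fix $\mu$ and a compact interval $I\subset(-\theta(\mu),\theta(\mu))$ whose endpoints are not eigenvalues of $\mathcal D$. Let $\lambda_1,\dots,\lambda_q$ be the eigenvalues of $\mathcal D$ in $I$, with multiplicity. If $p>0$, let $\omega>0$ be the least distance from $(k_j-K_\star)\cdot\mathfrak v_2$ to $2\pi\mathbb Z$, over the Fermi and Dirac points of $\mathcal B$.

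**Theorem 5.3.** *Assume (H1), (H2′) and (H3). For each small $\gamma>0$ there is a complex neighborhood $\Omega$ of $I$ such that the following hold for small $\delta$.*

*(a) The family $R^\delta(z):\mathscr H_\gamma\to\mathscr H_{-\gamma}$ continues meromorphically from $\operatorname{Im}z>0$ to $\Omega$. The bound (5.1) holds in this norm, with $(\mathcal D-z)^{-1}$ continued by (4.2), whenever $\epsilon(z):=\min\{1,\min_l|z-\lambda_l|\}\ge C\delta$.*

*(b) There are exactly $q$ poles in $\Omega$, counted as zeros of the determinant in §7.1. They satisfy $z_l=\lambda_l+O(\delta)$ and $\operatorname{Im}z_l\le0$. The real poles are exactly the eigenvalues of $A$ in $\Omega$.*

*(c) We have $\operatorname{Im}z_l=O(\delta^\infty)$. If $p>0$ and $\kappa$ is $\rho$-analytic, then $|\operatorname{Im}z_l|\le Ce^{-2\rho\omega/\delta}$.*

The proof also gives a unit vector $u=J\alpha+O(\delta)$, with $\mathcal D\alpha=\lambda_l\alpha$, such that $(A-\operatorname{Re}z_l)u$ is $O(\delta^\infty)$, respectively $O(e^{-\rho\omega/\delta})$. This is the metastable edge state.

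**Theorem 5.4.** *Assume (H1)–(H3). Let the edge be of armchair type, with $a=0$ and $\mu=0$. Each eigenvalue of $\mathcal D$ in $I$ is double, and the two eigenvalues of $A$ near it differ by $O(\delta^\infty)$. If $\kappa$ is $\rho$-analytic, they differ by $O(e^{-2\pi\rho/(3\delta)})$.*

### 5.3. Generic media

**Theorem 5.5.** *Fix a rational edge and $\mu$.*

*(a) Near any potential satisfying (H1), condition (H2′) holds on an open dense set of honeycomb potentials. Given such a potential and any $a$, condition (H4) holds on an open dense set of $W$.*

*(b) Assume (H1), (H2′), (H3) and (H4). For $\kappa$ in a residual subset of $\mathcal W$, and for each $I$, there is $\delta_0>0$ such that for all $\delta\in(0,\delta_0)$:*

- *if (H2) fails, $A$ has no eigenvalue in $I$, so every $z_l$ has $\operatorname{Im}z_l<0$;*
- *if (H2) holds, all eigenvalues of $A$ in $I$ are simple.*

*(c) In the setting of Theorem 5.4, assume also (H4) and the planar (H2). For these $\kappa$ and all small $\delta$, the spectrum of $H^\delta$ on $L^2(\mathbb R^2)$ has a gap within $O(\delta^2)$ of $E_D$.*

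By Baire's theorem, a generic $V$ satisfies (H2′) for all rational edges at once. Theorems 5.3 and 5.5(a)–(b) establish the conjecture of [FLW]. Part (c) decides, for generic media, between the two scenarios left open in [DW, §5.2.2].

## 6. The resolvent expansion

We proceed in three steps. We state an a priori estimate that reduces the equation $Au=f$ to the effective equation. We deduce Theorem 5.1 from it. We then prove the estimate fiber by fiber. The gain over [DW] comes from using a cutoff independent of $\delta$, and from measuring the error in the effective equation in $H^{-1}$.

### 6.1. Reduction to the effective operator

Call $\mathsf A$ *admissible* if
$$\mathsf A=\delta^{-1}L+\sum_im_i(\delta y)Q_i+O_{H^1\to L^2}(\delta).$$
Here the sum is finite, the $Q_i$ are fixed smooth periodic differential operators of order at most one, and the $m_i$ are complex-valued and bounded in $W^{1,\infty}$. The effective operator is $\mathsf D=h(D)+\sum m_i\langle Q_i\rangle$. By (3.1), $A-z$ is admissible, with effective operator $\mathcal D-z$.

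**Proposition 6.1.** *Let $\mathcal K$ be any finite set of elliptic points, and let $\mathsf A$ be admissible. For $u\in H^2$ put $N=\|u\|+\|\mathsf Au\|$ and $\alpha=\chi(\delta D)J^*u$. For small $\delta$,*
$$\|u\|_{H^2}+\|\alpha\|_{H^1}\le CN,$$
$$\|Lu\|+\|\Pi_{\rm near}u-J\alpha\|+\|\mathsf D\alpha-J^*\mathsf Au\|_{H^{-1}}\le C\delta N.$$
*If $\mathcal K=\mathcal F$, then also $\|u-J\alpha\|\le C\delta N$.*

*Proof of Theorem 5.1, assuming Proposition 6.1.* 1. By ellipticity and duality, $\|(\mathcal D-z)^{-1}\|_{H^{-1}\to L^2}\le C/\epsilon(z)$. For $f=(A-z)u$, the proposition gives
$$\|\Pi_{\rm near}u-J(\mathcal D-z)^{-1}J^*f\|\le C\delta\,\epsilon(z)^{-1}(\|u\|+\|f\|). \tag{6.1}$$
In case (a) we may replace $\Pi_{\rm near}u$ by $u$. If $\epsilon(z)/\delta$ is large, we absorb $\|u\|$ and get $\|u\|\le C\|f\|/\epsilon(z)$. Since $A$ is self-adjoint, $A-z$ is invertible, and (6.1) yields (5.1). In case (b), insert $\|u\|\le\|f\|/|\operatorname{Im}z|$ into (6.1) to get (5.2).

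2. On the cylinder, $J^*f=0$ imposes finitely many linear conditions on the restriction of $f$ to each circle $y=\mathrm{const}$. They do not depend on $\delta$, and they have constant rank on some interval of $y$. So there is a fixed smooth, compactly supported $f\neq0$ with $J^*f=0$. The leading term annihilates $f$, while
$$\|f\|^2\le\|(H^\delta-E_D-\delta\bar z)f\|\,\|R^\delta(z)f\|\le C\|R^\delta(z)f\|.$$
This is the lower bound.

3. For (5.3), put $G=\delta R^\delta(z)$, $G_0=\delta R_0^\delta(z)$ and $\epsilon=|\operatorname{Im}z|$. By the proposition, $\|G\|_{L^2\to H^2}\le C/\epsilon$ and $\|LG\|+\|LG_0^*\|\le C\delta/\epsilon$.

Write $1-\Pi_{\rm near}$ as a finite sum of smooth multipliers $\varphi(k)$ with small supports. Let $\Pi_k$ be the smooth rank-one projector for the eigenvalue near $E_D$, or $0$ if $\operatorname{supp}\varphi$ misses $\mathcal F$. Denote by $\varphi\Pi$ the operator with fibers $\varphi(k)\Pi_k$. Since $\varphi$ commutes with $G_0$,
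$$\varphi(G-G_0)=-G_0\,\varphi\,m(\delta y)QG+O(\delta/\epsilon^2).$$
We have $\|G_0\varphi(1-\Pi)\|\le C\|LG_0^*\|$, so we may replace $\varphi$ by $\varphi\Pi$ on the right.

Integration by parts in $k$ shows that the kernel of $\varphi\Pi$ decays rapidly off the diagonal. By Schur's test, $[\varphi\Pi,m(\delta y)]=O(\delta)$. Finally, the symmetry behind (4.1) gives $\Pi_kQ\Pi_k=0$, so $\|\varphi\Pi QG\|\le C\|LG\|$. Hence $\varphi(G-G_0)=O(\delta/\epsilon^2)$. ∎

*Proof of Corollary 5.2.* Take $\zeta\in C_c^\infty(\mathbb R^2)$ with $\|\zeta\|=1$, and set
$$S_RF(\tau,x)=R^{-1}\zeta(x/R)\,F(\mathbf n\cdot x+\tau,x).$$
This maps into $L^2(\mathbb R_\tau;L^2(\mathbb R^2))$, and $\|S_RF\|\to\|F\|$ as $R\to\infty$. It commutes with multiplication by $\Phi^\top$ and $\overline\Phi$, and it intertwines $\nabla_x+\mathbf n\partial_t$ with $\nabla$ up to $O(1/R)$. So, up to $o(1)$, it intertwines the two augmented resolvents with the planar ones for $m(X)=\kappa(\mathbf n\cdot X+\delta\tau)$. Apply (5.1), which is uniform in $\tau$, and let $R\to\infty$. If $|\operatorname{Im}z|\le C\delta$, the claim is trivial. ∎

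### 6.2. Proof of Proposition 6.1

1. The definition of $\mathsf A$ gives $\|Lu\|\le C\delta(\|\mathsf Au\|+\|u\|_{H^1})$. Since $\|u\|_{H^2}\le C(\|Lu\|+\|u\|)$, we get $\|u\|_{H^2}\le CN$ and $\|Lu\|\le C\delta N$.

2. Fix $k\in\mathcal K$, and let $\Pi_k$ project onto the kernel of $L$ in $L^2_k$. Put $L(\xi)=L+\xi\cdot P+|\xi|^2$. For $v\in H^2_k$, let
$$n_1=\|(1-\Pi_k)v\|_{H^2},\qquad n_2=|\xi|\,\|\Pi_kv\|.$$
Since $L\Phi^k=0$,
$$\langle\Phi^k,L(\xi)v\rangle=h_k(\xi)\langle\Phi^k,v\rangle+O\big(|\xi|(n_1+n_2)\big). \tag{6.2}$$
By ellipticity of $k$, we have $n_2\le C\|L(\xi)v\|+C|\xi|(n_1+n_2)$. Also
$$n_1\le C\|Lv\|\le C\|L(\xi)v\|+Cn_2+C|\xi|n_1.$$
For $\xi$ in a small fixed ball, these two inequalities give
$$n_1+n_2\le C\|L(\xi)v\|. \tag{6.3}$$
The support of $\chi$ is chosen inside these balls, and so small that its translates by $\mathcal K$ are embedded and disjoint in $\mathcal B$.

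3. Put $S=\chi(\delta D)$ and $v(\xi)=e^{-i\xi\cdot x}\tilde u(k+\xi)$. Under this identification, $L$ acts on $v(\xi)$ as $L(\xi)$. The Fourier transform of the $k$ block of $\alpha$, at frequency $\xi/\delta$, is $\delta^{d/2}\chi(\xi)\langle\Phi^k,v(\xi)\rangle$. The operator $JS^2J^*$ acts on $v(\xi)$ as $\chi(\xi)^2\Pi_k$.

Plancherel's identity, (6.2) and (6.3) now give
$$\|\alpha\|+\|\nabla\alpha\|\le C\|u\|+C\delta^{-1}\|Lu\|,\qquad \|\Pi_{\rm near}u-JS\alpha\|\le C\|Lu\|,$$
$$\|\delta^{-1}SJ^*Lu-h(D)\alpha\|_{H^{-1}}\le C\|Lu\|,\qquad \|SJ^*Q_iu-\langle Q_i\rangle\alpha\|\le C\|Lu\|.$$
In the third bound, the error in (6.2), divided by $\delta$, is $O(|\xi/\delta|\,\|L(\xi)v\|)$. The $H^{-1}$ norm absorbs the factor $|\xi/\delta|$.

4. We have $J^*m_i(\delta y)=m_iJ^*$. Since $m_i$ is Lipschitz, $\|[S,m_i]\|\le C\delta$. Moreover $1-S$ is $O(\delta)$ from $H^1$ to $L^2$, and from $L^2$ to $H^{-1}$. Together with Steps 1 and 3, these facts prove the stated bounds.

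If $\mathcal K=\mathcal F$, then $L$ is uniformly invertible on the fibers in the support of $1-\Pi_{\rm near}$. Hence $\|u-\Pi_{\rm near}u\|\le C\|Lu\|$. ∎

### 6.3. Bordered operators

**Lemma 6.2.** *Let $\mathcal K=\mathcal F$. Suppose $\mathsf A$ and $\mathsf A^*$ are admissible, with effective operators $\mathsf D$ and $\mathsf D^*$. For $i=1,2$, let $B_i:\mathbb C^{n_i}\to\mathscr H$ and $b_i:\mathbb C^{n_i}\to L^2$ be uniformly bounded, with $J^*B_i=b_i+O_{H^{-1}}(\delta)$. Put*
$$\mathcal M=\begin{pmatrix}\mathsf A&B_1\\B_2^*&0\end{pmatrix},\qquad \mathcal M_0=\begin{pmatrix}\mathsf D&b_1\\b_2^*&0\end{pmatrix},\qquad \mathbf J=\begin{pmatrix}J&0\\0&1\end{pmatrix}.$$
*If $\mathcal M_0^{-1}$ is uniformly bounded, then $\mathcal M$ is invertible for small $\delta$. Its inverse is uniformly bounded into $H^2\oplus\mathbb C^{n_1}$, and $\mathcal M^{-1}=\mathbf J\mathcal M_0^{-1}\mathbf J^*+O(\delta)$.*

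*Proof.* Let $\mathcal M(u,c)=(f,g)$ and $N'=\|u\|+|c|+\|f\|$. Proposition 6.1 gives $u=J\alpha+O(\delta N')$, with $\|\alpha\|_{H^1}\le CN'$, and
$$\mathsf D\alpha+b_1c=J^*f+O_{H^{-1}}(\delta N'),\qquad b_2^*\alpha=g+O(\delta N').$$
By ellipticity and duality, $\mathcal M_0^{-1}$ is bounded from $H^{-1}\oplus\mathbb C^{n_2}$ to $L^2\oplus\mathbb C^{n_1}$. Thus
$$(u,c)=\mathbf J\mathcal M_0^{-1}\mathbf J^*(f,g)+O(\delta N').$$
Absorbing the error gives $N'\le C(\|f\|+|g|)$. The same argument applies to $\mathcal M^*$, so $\mathcal M$ is invertible. ∎

## 7. Resonances and splitting

We assume the hypotheses of Theorem 5.3. Take $\gamma\le\sigma/8$ small. Let $\Omega$ be a thin rectangle around $I$ on which $|\operatorname{Im}\eta_j^0|\le\gamma/4$. All constructions are made on a slightly larger rectangle, so that Cauchy estimates hold on $\Omega$.

### 7.1. Outgoing waves and a Grushin problem

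Let $A_j$ be the periodic operator obtained from $A$ by replacing $\kappa$ with $s_j$. By (4.1), the fiber of $\delta A_j$ at $k_j+\xi$ has a simple analytic eigenvalue
$$v_j\xi+\delta\mu v_j'+O(|\xi|^2+\delta^2).$$
The implicit function theorem gives solutions of $(A_j-z)e_j=0$, holomorphic in $z$, of the form
$$e_j=\delta^{1/2}e^{i\eta_jX}\phi_j,\qquad \eta_j=\eta_j^0+O(\delta),\qquad \phi_j=\Phi^{k_j}+O_{C^2}(\delta)\in L^2_{k_j}.$$
For real $z$, $\eta_j$ is real. Hence $\operatorname{Im}\eta_j=(v_j^{-1}+O(\delta))\operatorname{Im}z$.

Put $\psi_j(X)=(1+e^{-4s_j\gamma X})^{-1}$. We call $u$ *outgoing* if
$$u=u_0+\sum_{j=1}^pc_j\psi_je_j,\qquad u_0\in H^2_\gamma,\quad c\in\mathbb C^p. \tag{7.1}$$
This representation is unique, because the $e_j$ have distinct Floquet multipliers and $|\operatorname{Im}\eta_j|<\gamma$. For $\operatorname{Im}z>0$, outgoing functions lie in $H^2$.

Let $\alpha_1,\dots,\alpha_q$ be orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_q$, each lying in a single Dirac block. Put $bg=\sum g_l\alpha_l$ and $B=Jb$. Given $f\in\mathscr H_\gamma$ and $g\in\mathbb C^q$, we seek an outgoing $u$ and $g'\in\mathbb C^q$ with
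$$(A-z)u+Bg'=f,\qquad B^*u_0=g. \tag{7.2}$$

**Proposition 7.1.** *For small $\delta$ and $z\in\Omega$, problem (7.2) has a unique solution. The map $(f,g)\mapsto(u_0,c,g')$ is uniformly bounded and holomorphic in $z$. Write $u=Ef+E_+g$ and $g'=E_-f+E_{-+}g$. Then, with $u$ measured in $\mathscr H_{-\gamma}$,*
$$E=J(\mathcal D-z)^{-1}(1-bb^*)J^*+O(\delta),\qquad E_+=B+O(\delta),\qquad E_-=B^*+O(\delta),$$
$$E_{-+}=z-\operatorname{diag}(\lambda_l)+O(\delta).$$
*For $f=0$ we have $u_0=Bg+O(\delta|g|)$ in $\mathscr H_\gamma$.*

When $f=0$, write $c=\Gamma(z)g$. Each row and column of $\Gamma$ and $E_{-+}$ is attached to a point of $\mathcal F$.

**Proposition 7.2.** *Let $F$ be an entry of $\Gamma$ or $E_{-+}$ whose row and column are attached to distinct points $k,k'$. Put $\omega_F=\operatorname{dist}((k-k')\cdot\mathfrak v_2,2\pi\mathbb Z)>0$. Then $F=O(\delta^\infty)$, uniformly on $\Omega$. If $\kappa$ is $\rho$-analytic and $\gamma$ is small enough, then $F=O(e^{-\rho\omega_F/\delta})$.*

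*Proof of Theorem 5.3, assuming Propositions 7.1 and 7.2.* 1. A nonzero outgoing solution of $(A-z)u=0$ exists exactly when $\det E_{-+}(z)=0$. This cannot happen for $\operatorname{Im}z>0$, since $A$ is self-adjoint. There we have
$$(A-z)^{-1}=E-E_+E_{-+}^{-1}E_-. \tag{7.3}$$
The right side is the required continuation. For $\epsilon(z)\ge C\delta$,
$$E_{-+}^{-1}=(z-\operatorname{diag}\lambda_l)^{-1}+O(\delta\epsilon(z)^{-2}),$$
which proves (a). By Rouché's theorem, $\det E_{-+}$ has $q$ zeros $z_l=\lambda_l+O(\delta)$.

The meromorphic map $f\mapsto(u_0,c)$ inverts $(u_0,c)\mapsto(A-z)u$, so it has a pole at each $z_l$. Its leading Laurent coefficient takes values in outgoing solutions. Since (7.1) is unique, the poles of (7.3) are exactly the $z_l$, and the leading coefficient of (7.3) also takes values in outgoing solutions.

2. If $(A-z)u=0$ and $\zeta(X)$ is a real cutoff, then
$$2\operatorname{Im}z\,\langle u,\zeta u\rangle=\langle u,i[A,\zeta]u\rangle,\qquad i[A,\zeta]=\zeta'\,\mathfrak K_2\cdot P+O\big(\delta(|\zeta'|+|\zeta''|)\big). \tag{7.4}$$
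Let $z$ be real and $u$ outgoing. Take $\zeta(X)=\zeta_0(X/R)$, with $\zeta_0=1$ near $0$, and let $R\to\infty$. The terms containing $u_0$ vanish in the limit. So do the cross terms, because the Floquet multipliers are distinct. We are left with
$$\sum_j|v_j||c_j|^2=O(\delta)|c|^2.$$
Hence $c=0$, and $u\in H^2_\gamma$ is an eigenfunction.

Conversely, let $z$ be an eigenvalue with spectral projector $\mathsf P$. Then $it(A-z-it)^{-1}\to-\mathsf P$ strongly as $t\downarrow0$, so $z$ is a simple pole with residue $-\mathsf P$. This proves (b). With Step 1, it also shows that the whole eigenspace lies in $H^2_\gamma$.

3. If $p=0$, there is nothing to prove in (c). Otherwise let $\varepsilon$ be the bound on $\|\Gamma\|$ from Proposition 7.2. Take a unit vector $g\in\ker E_{-+}(z_l)$, and let $u=E_+g$. Then $|c|\le\varepsilon$ and $\|u_0\|\asymp1$.

The functions $(A-z)(\psi_je_j)$ are bounded in $\mathscr H_\gamma$; see (7.5) below. So $\|(A-z_l)u_0\|\le C\varepsilon$, and $|\operatorname{Im}z_l|\le C\varepsilon$. After normalization, $u_0$ is the metastable state.

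Now use (7.4) with $\zeta=1$ on $|X|\le R$ and $\zeta=0$ on $|X|\ge R+1$, where $e^{-\gamma R}=\varepsilon$. We have $\langle u,\zeta u\rangle\ge1/C$, so
$$|\operatorname{Im}z_l|\le C\big(e^{-2\gamma R}+\varepsilon^2e^{C\varepsilon R}\big)\le C\varepsilon^2 .$$
This proves (c). ∎

*Proof of Theorem 5.4.* Here $p=0$, and (7.2) is also well posed with $\gamma=0$, with the same $E_{-+}$. Conjugation preserves $\mathscr H$ and commutes with $A$. Since $\overline{\Phi_1^K}=\Phi_2^{K'}$ and $\vartheta^{K'}=-\vartheta^K$, it induces a symmetry of $\mathcal D$ that exchanges the two blocks. The eigenvalues of $\mathcal D$ in $I$ are therefore double.

Shrink $I$ so that it contains only one of them, and choose $J\alpha_2=\overline{J\alpha_1}$. For real $z$, the matrix $E_{-+}$ is Hermitian and satisfies $E_{-+}=\sigma_1\overline{E_{-+}}\sigma_1$. Thus
$$E_{-+}(z)=\begin{pmatrix}e(z)&F(z)\\\overline{F(z)}&e(z)\end{pmatrix},\qquad E_{-+}'(z)=1+O(\delta).$$
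Each of $e\pm|F|$ vanishes exactly once, and the two zeros differ by at most $C\sup|F|$. Apply Proposition 7.2, with $\omega_F=2\pi/3$. ∎

### 7.2. Proof of Proposition 7.1

1. We first record an averaging estimate. Let $k\in\mathcal F$, let $\phi\in L^2_k$ be smooth, and let $\beta\in H^1(\mathbb R)$. Up to $O_{H^{-1}}(\delta\|\beta\|_{H^1})$, the function $J^*(\delta^{1/2}\beta(\delta y)\phi)$ equals $\beta\langle\Phi^k,\phi\rangle$ in the block $k$ and zero in the other blocks.

Indeed, each component has the form $\beta(X)G(X/\delta)$. The function $G$ is periodic in the block $k$. In the other blocks it is pseudo-periodic with multiplier different from $1$. In all cases, $G$ minus its mean has a bounded primitive, and an integration by parts gives the claim.

2. Put $w=\cosh\gamma X$. Then $\mathsf A=w(A-z)w^{-1}$ and its adjoint are admissible, because
$$\delta^{-1}wLw^{-1}=\delta^{-1}L+i\gamma\tanh(\gamma X)\,\mathfrak K_2\cdot P+O(\delta).$$
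The effective operator is $w(\mathcal D-z)w^{-1}$.

The functions $F_j=(A-z)(\psi_je_j)$ satisfy
$$F_j=\delta^{1/2}e^{i\eta_j^0X}\big(-i\psi_j'\,\mathfrak K_2\cdot P+(\kappa-s_j)\psi_jQ\big)\Phi^{k_j}+O_{\mathscr H_\gamma}(\delta). \tag{7.5}$$
By Step 1 and (4.1), $J^*wF_j$ equals $-iv_jw\psi_j'e^{i\eta_j^0X}$ in the block $k_j$, up to $O_{H^{-1}}(\delta)$. This is $w$ times $(\mathcal D-z)(\psi_je^{i\eta_j^0X})$. Likewise $J^*w^{\pm1}B=w^{\pm1}b+O_{H^{-1}}(\delta)$.

So (7.2) has the form in Lemma 6.2, with $B_1=w(F_1,\dots,F_p,B)$ and $B_2=w^{-1}B$. The effective problem is (7.2) with $A,B,e_j$ replaced by $\mathcal D,b,e^{i\eta_j^0X}$.

3. The effective problem is block diagonal. In a Fermi block, (4.2) gives its unique solution. In the Dirac blocks, with $\gamma=0$, the spectral theorem gives the solution
$$\alpha=(\mathcal D-z)^{-1}(1-bb^*)f+bg,\qquad g'=b^*f+(z-\operatorname{diag}\lambda_l)g.$$
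As $\gamma\to0$, we have $w\mathcal Dw^{-1}-\mathcal D\to0$ and $w^{\pm1}b\to b$. Invertibility therefore persists for small $\gamma$, with the same formula.

Lemma 6.2 now applies. It gives the stated expansions, since $\psi_je_j=\delta^{1/2}\psi_je^{i\eta_j^0X}\Phi^{k_j}+O_{\mathscr H_{-\gamma}}(\delta)$. ∎

### 7.3. Proof of Proposition 7.2

1. We slide the wall relative to the lattice. In (7.2), replace $\kappa$, $\psi_j$ and $\alpha_l$ by their translates under $X\mapsto X+\tau$, and replace $e_j$ by $e^{i\eta_j\tau}e_j$. Let $F(\tau)$ be the resulting entry.

For real $|\tau|\le1$, the effective problem is a translate of the original one, so Lemma 6.2 applies uniformly. Each $\tau$-derivative of the bordered operator is bounded uniformly in $\delta$, since the large term $\delta^{-1}L$ does not depend on $\tau$. Hence $|\partial_\tau^nF|\le C_n$.

2. Translation by $\mathfrak v_2$ in $x$ turns the problem at $\tau$ into the problem at $\tau+\delta$. It multiplies each coordinate of $g$, $g'$ and $c$ attached to a point $k$ by $e^{ik\cdot\mathfrak v_2}$. By uniqueness,
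$$F(\tau+\delta)=e^{i\nu}F(\tau),\qquad \nu=(k-k')\cdot\mathfrak v_2. \tag{7.6}$$
The $n$-th finite difference of $F$ with step $\delta$ is therefore $(e^{i\nu}-1)^nF(0)$. By Step 1 it is $O(\delta^n)$. This proves $F(0)=O(\delta^\infty)$.

3. Let $\kappa$ be $\rho$-analytic, and take $4\gamma\rho<\pi$, so that the $\psi_j$ are holomorphic in the strip. The $\alpha_l$ solve linear ODEs, so they extend to the strip. By Gronwall's inequality on vertical segments, they keep their decay.

Allow $|\operatorname{Re}\tau|\le1$ and $|\operatorname{Im}\tau|\le\rho$, and use $b(\cdot+\bar\tau)$ in the constraint $B^*u_0=g$. The problem then depends holomorphically on $\tau$.

The effective operator at $\tau$ is a compact perturbation of the one at $0$, so it has index zero. An element of its kernel solves a linear ODE with holomorphic coefficients and a holomorphic decaying source. Continue this solution and shift it by $-\tau$. Gronwall's inequality preserves the weighted space, and Cauchy's theorem preserves the constraint. We obtain an element of the kernel at $\tau=0$, which must vanish.

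Thus the effective problem is invertible, uniformly on the compact set of $(\tau,z)$. By Lemma 6.2, $F$ is holomorphic and bounded there, uniformly in $\delta$.

4. By (7.6), $F(\tau)=\sum_{n\in\mathbb Z}\hat F_ne^{i(\nu+2\pi n)\tau/\delta}$. Computing $\hat F_n$ on the lines $\operatorname{Im}\tau=\pm\rho$ gives $|\hat F_n|\le Ce^{-\rho|\nu+2\pi n|/\delta}$. Summing over $n$ completes the proof. ∎

## 8. Generic media

### 8.1. Generic domain walls

*Proof of Theorem 5.5(b).* Fix $\kappa_0\in\mathcal W$ and a compact interval in the gap. Enlarge it to an interval $I$ as in §5.2. Keep the border $b$ associated with $\kappa_0$. There is a neighborhood $U$ of $\kappa_0$, bounded in $C^1$, on which the effective problem stays uniformly invertible, for both weights $\gamma$ and $2\gamma$.

By §7, for $\kappa\in U$, $z\in I$ and $\delta<\delta_0$:

- $A-z:H^2_\gamma\to\mathscr H_\gamma$ is Fredholm of index $-p$;
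- its kernel is the eigenspace of $A$, and lies in $H^2_{2\gamma}$;
- its cokernel is the space of solutions in $\mathscr H_{-\gamma}$.

Since $\mathcal W$ is second countable and countably many intervals exhaust the gap, it suffices to show that the exceptional set is meager in $U$. Below, $Q[f]$ is understood as conjugated by $e^{i\delta\mu\ell\cdot x}$.

1. We claim that, after decreasing $\delta_0$, any two nonzero solutions $g,u\in\mathscr H_{-\gamma}$ of the same equation $(A-z)u=0$ satisfy
$$\langle g,Q[f(y)]u\rangle\neq0\quad\text{for some }f\in C_c^\infty(\mathbb R). \tag{8.1}$$
Otherwise, take normalized counterexamples with $\delta_n\to0$. We may assume that $z_n$ converges and that $\kappa_n$ converges locally uniformly.

Proposition 6.1, applied to $w^{-1}(A-z_n)w$, gives $g_n=J\beta_n+O_{\mathscr H_{-\gamma}}(\delta_n)$. Here $\beta_n$ is bounded in $H^1_{-\gamma}$, is bounded below in $H^0_{-\gamma}$, and solves the effective equation up to $O(\delta_n)$ in $H^{-1}_{-\gamma}$.

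The adjoint of the effective bordered operator is invertible. So the pairings of $\beta_n$ with its finitely many border functions cannot all tend to zero. A subsequence therefore converges weakly, and locally uniformly, to a nonzero solution $\beta$ of the limiting ODE. In particular $\beta(0)\ne0$.

It follows that $\delta_n^{-1/2}g_n\to\Phi^\top\beta(0)$ in $L^2_{\rm loc}$, and then in $H^1_{\rm loc}$ by elliptic regularity. The same holds for $u_n$. The two limits contradict (H4).

2. Suppose that at $(\delta_1,z_1,\kappa_1)$ the eigenspace has dimension $n\ge1$, with $2n+p\ge4$. Since $p$ is even, this covers every eigenvalue if $p>0$, and every multiple eigenvalue if $p=0$.

Work with the fixed weight $\cosh(\gamma\delta_1y)$. For $\delta$ near $\delta_1$, this space contains all the eigenfunctions, and $A-z$ is $C^1$ in $(\delta,z,\kappa)$. The Schur complement with respect to the kernel and cokernel is a $C^1$ matrix function $\mathsf S(\delta,z,\kappa)$ of size $(n+p)\times n$. It vanishes at the nearby points where the eigenspace has dimension $n$. At the base point,
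$$\partial_\kappa\mathsf S\cdot\dot\kappa=\big(\langle g_i,Q[\dot\kappa(\delta_1y)]u_j\rangle\big)_{ij},$$
where $(g_i)$ and $(u_j)$ are bases of the cokernel and the kernel.

Regard these entries as functionals of $\dot\kappa\in C_c^\infty$. They define a linear map on $\mathbb C^{n+p}\otimes\mathbb C^n$. By (8.1), its kernel contains no rank-one tensor. Rank-one tensors form a projective variety of dimension $2n+p-2$, so the kernel has codimension at least $2n+p-1\ge3$. (This is Hopf's lemma on bilinear maps.)

We can therefore choose three real or imaginary parts of entries of $\mathsf S$, forming a map $\mathsf s$ into $\mathbb R^3$, and a three-dimensional space $Y\subset C_c^\infty(\mathbb R,\mathbb R)$, such that $\partial_Y\mathsf s$ is invertible near the base point.

3. For each nearby $\kappa$, the zero set of $\mathsf s$ in $\mathbb R^2_{\delta,z}\times(\kappa+Y)$ is locally a $C^1$ surface. Its projection to $\kappa+Y$ has measure zero.

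Take a small closed product neighborhood of the base point, compact in $(\delta,z)$. The zero set of $\mathsf s$ in it projects to a closed subset of $U$, which has empty interior by the previous paragraph. For each $n$, countably many such neighborhoods cover all the base points. The exceptional set is thus meager. ∎

*Proof of Theorem 5.5(c).* Use the notation of the proof of Theorem 5.4, at the eigenvalue $0$. Let $z_0=O(\delta)$ be the zero of $e$. By part (b), $F(z_0)\neq0$.

In each block, $h(\ell)$ anticommutes with $\mathcal D|_{\mu=0}$. So the zero modes are eigenfunctions for every $\mu$, with opposite eigenvalues $\pm v_F|\ell|\mu$. Lemma 6.2 applies for small complex $\mu$, and Cauchy's estimate gives
$$E_{-+}(z_0,\mu)=\begin{pmatrix}0&F(z_0)\\\overline{F(z_0)}&0\end{pmatrix}\pm v_F|\ell|\mu\,\sigma_3+O(\delta|\mu|).$$
For real $\mu$, the singular values of the main part equal $(|F(z_0)|^2+v_F^2|\ell|^2\mu^2)^{1/2}$. Hence $A-z_0$ is invertible for $|\mu|\le\mu_1$, with $\mu_1$ small and fixed.

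For $\mu_1\le|\mu|\le M$ we have $\mathcal D^2\ge v_F^2|\ell|^2\mu_1^2$, and Theorem 5.1 applies. For $M\le|\mu|\le\pi/\delta$, the planar (H2) and (6.3) give $\|Lu\|\ge c\,\delta|\mu|\,\|u\|_{H^1}$ on $\mathscr L^2_{\delta\mu}$. This dominates the perturbation if $M$ is large. So $E_D+\delta z_0$ lies in the resolvent set of every fiber of $H^\delta$. ∎

### 8.2. Generic bulk operators

*Proof of Theorem 5.5(a), condition (H2′).* 1. Condition (H1) persists under small honeycomb perturbations, with $E_D$ analytic in $V$. By (6.3), no other point of $\mathcal F$ appears near the Dirac points. By the analytic Fredholm theorem, $\mathcal F$ is finite.

Near each other point, $\mathcal F$ is the real zero set of a determinant, namely that of $L$ restricted to its spectral subspace near $0$. This determinant is analytic in $V$ and in the parameter $t$ along $\mathcal B$, and it is real for real arguments.

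The number of distinct complex zeros and the dimensions of the kernels are bounded and semicontinuous. They are therefore locally constant on an open dense set of $V$. On this set each real zero $t(V)$ has constant order, stays real, and is smooth in $V$. Its kernel has a smooth orthonormal basis $\phi_1,\dots,\phi_n$ fixed by $\mathcal{PC}$. The matrix $v=\langle\mathfrak K_2\cdot P\rangle$ is real symmetric in this basis. We show that (H2′) holds on this set.

2. Suppose it fails at a point $k$. Then, for all nearby $V$, either $n\ge2$, or $n=1$ and $v=0$. Moving the base potential, we may assume that $v$ vanishes identically or nowhere.

Choose a smooth real symmetric matrix $c(V)\neq0$ with $\operatorname{tr}(cv)=0$. At the base potential we can arrange $\operatorname{tr}c\ne0$, unless $v$ is a nonzero multiple of the identity. Let $\Pi_K(x,x')$ be the kernel of the Dirac projector, and define
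$$N(x,x')=\sum_{g}\Big[\sum_{i,j}c_{ij}\phi_i(gx)\overline{\phi_j(gx')}-\frac{\operatorname{tr}c}{2}\,\Pi_K(gx,gx')\Big].$$
The sum runs over the six rotations by multiples of $\pi/3$. The function $N$ is real and symmetric, and $LN(\cdot,x')=0$.

We check that $N\not\equiv0$. If $\operatorname{tr}c\ne0$, its component of quasimomentum $K$ is nonzero. Otherwise $v$ is definite. Then $2k\notin\Lambda^*$, since at such points $\mathcal C$ acts on the kernel and anticommutes with $v$. The six rotations of $k$ are thus distinct, and the six terms cannot cancel.

3. Differentiate $L\phi_i=0$ in the direction of a honeycomb potential $U$:
$$\int U\phi_i\overline{\phi_j}-\dot E_D\,\delta_{ij}+\dot t\,v_{ij}=0,\qquad \dot E_D=\frac12\int U\,\Pi_K(x,x).$$
Contracting with $c$ removes $\dot t$. Since $U$ is arbitrary, $N(x,x)\equiv0$ for all nearby $V$.

4. Write $N(x,x')=\sum c'_{ij}\phi'_i(x)\overline{\phi'_j(x')}$, where the $\phi_i'$ are the rotated Bloch waves and $c'$ is real symmetric. Let $L_i^{-1}$ be the reduced resolvent at the quasimomentum of $\phi_i'$. Differentiating $N(x,x)=0$ in the direction $U$ shows that
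$$\operatorname{Re}\sum_{i,j}c'_{ij}\,L_i^{-1}(U\phi_i')\,\overline{\phi_j'}$$
lies in a fixed finite-dimensional space of smooth functions. Indeed, all other terms are fixed smooth functions multiplied by scalars that depend on $U$.

This space is closed in the distributions. We may therefore let $U$ tend to the sum of point masses over the orbit of a point $x'$ with trivial stabilizer. Near $x'$ we then have $L_i^{-1}(U\phi_i')=\phi_i'(x')\,\mathsf G+C^\infty$, where
$$\mathsf G(x)=-\frac1{2\pi}\log|x-x'|+O(1)$$
is a real local fundamental solution of $L$. Thus $\mathsf G\,N(\cdot,x')$ is smooth near $x'$.

If $N(\cdot,x')\not\equiv0$, it vanishes to some finite order $r$ at $x'$, by strong unique continuation. Along a suitable ray, the product then behaves like $|x-x'|^r\log|x-x'|$, which is impossible for a smooth function. So $N(\cdot,x')\equiv0$ for a dense set of $x'$. This contradicts Step 2. ∎

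*Proof of Theorem 5.5(a), condition (H4).* Openness follows from the compactness of the set of normalized pairs $(\phi,\psi)$.

By unique continuation, no product $\bar\phi\psi$ vanishes identically. By compactness, there are points $x_1,\dots,x_n$ with $\max_l|\bar\phi\psi(x_l)|\ge c>0$ for all normalized pairs. Move them slightly, so that the $2n$ numbers $\pm y(x_l)$ are distinct modulo $1$.

Let $W_0$ be the odd periodization of a sum of narrow bumps of integral one at the $x_l$. Let $f_l$ have small support and equal $1$ near $y(x_l)$. Then $\langle\phi,f_lW_0\psi\rangle$ is uniformly close to $\bar\phi\psi(x_l)$.

Consider the set of $t\in\mathbb C$ for which the equations
$$\langle\phi,Q[f_l]\psi\rangle+t\,\langle\phi,f_lW_0\psi\rangle=0,\qquad 1\le l\le n,$$
have a solution with $\phi,\psi\neq0$. The equations are bilinear in $(\bar\phi,\psi)$, so this set is algebraic, by elimination theory. It omits all large $t$, so it is finite. Hence $W+tW_0$ satisfies (H4) for all but finitely many real $t$. ∎
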